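# Classifying spaces of fusion systems: Miller's conjecture and the failure of functoriality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Haynes Miller's conjecture that the classifying spaces of $p$-local finite groups are exactly the $p$-complete spaces admitting a retractive transfer to a finite $p$-subgroup. We deduce it from a stronger theorem, which recognizes these spaces from mod $p$ cohomology. We also determine the saturated fusion systems $\mathcal F$ for which every morphism out of $\mathcal F$ is induced by a map of classifying spaces. Finally we show that, at every prime, no classifying space functor on saturated fusion systems exists.

## 1. Introduction

Fix a prime $p$, put $k=\mathbb F_p$, and write $H^*=H^*(-;k)$. A saturated fusion system $\mathcal F$ over a finite $p$-group $S$ has a unique centric linking system $\mathcal L$, by Chermak [Ch] (see also [Ol]). It therefore has a classifying space $B\mathcal F=|\mathcal L|^\wedge_p$, with a map $\theta\colon BS\to B\mathcal F$. The map $\theta^*$ is injective, and its image is the ring $H^*(\mathcal F)$ of stable elements [BLO2, Theorem 5.8].

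Ragnarsson [R1] developed the stable version of this theory and proved that classifying *spectra* are functorial. Two unstable questions motivated that paper: Miller's proposed characterization of the spaces $B\mathcal F$, and the existence of a classifying *space* functor. We answer both.

### Miller's conjecture

A *retractive transfer* for $f\colon BS\to X$ is a stable map $t\colon\Sigma^\infty_+X\to\Sigma^\infty_+BS$ such that, writing $f$ also for $\Sigma^\infty_+f$,
$$f t\simeq \mathrm{id},\qquad (1\wedge t)\Delta_X\simeq(f\wedge1)\Delta_{BS}\,t. \tag{1.1}$$
Suppose that $X$ is connected, $p$-complete and nilpotent, with finite fundamental group, and that $H^*BS$ is a finite $H^*X$-module. Miller conjectured that if $f$ has a retractive transfer, then $X$ is the classifying space of a $p$-local finite group over $S$.

Ragnarsson [R2] proved the converse, and proved the conjecture for elementary abelian $S$. The best previous general result is due to Ragnarsson and Stancu [RS]. They associate a saturated fusion system to the idempotent $tf$, and prove the conjecture under two extra assumptions: that $[BP,X]\to\{BP_+,X_+\}$ is injective for all $P\le S$, and that $f$ preserves centric subgroups.

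Call $f$ *faithful* if it is not null-homotopic on any subgroup of order $p$. This holds whenever $H^*BS$ is finite over $H^*X$. For faithful $f$, a homomorphism $\chi\colon P\to S$ of $p$-groups is injective if and only if $f\circ B\chi$ is faithful.

**Theorem A.** *Let $S$ be a finite $p$-group, $X$ a connected $p$-complete space, and $f\colon BS\to X$ a faithful map. The following are equivalent.*

1. *There are a saturated fusion system $\mathcal F$ over $S$ and an equivalence $B\mathcal F\simeq X$ under $BS$.*
2. *The map $f$ has a retractive transfer.*
3. *The map $f^*$ is injective, with image $H^*(\mathcal F_0)$ for some saturated fusion system $\mathcal F_0$ over $S$.*
4. *The map $f^*$ is injective, and its image is the image of an idempotent endomorphism of $H^*BS$ that is a linear combination of maps $\mathrm{tr}_Q^S\circ\psi^*$, with $Q\le S$ and $\psi\colon Q\to S$ injective.*

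*In particular, Miller's conjecture holds.*

The implication (1)⇒(2) is proved in [R2], and (1)⇒(3)⇒(4) is [BLO2, Theorem 5.8 and Proposition 5.5]. We prove (4)⇒(1) and (2)⇒(4). Conditions (3) and (4) concern only the ring homomorphism $f^*$.

### Functoriality

A *morphism* $\gamma\colon\mathcal F\to\mathcal F'$ is a fusion-preserving homomorphism $S\to S'$. Call it *realizable* if there is a map $g\colon B\mathcal F\to B\mathcal F'$ with $g\theta\simeq\theta' B\gamma$.

Every morphism is realizable stably [R1]. Castellana and Libman [CL] showed that every morphism becomes realizable after composition with the diagonal into a large enough wreath product. Puig [Pu, §1.11] asked whether morphisms lift to his perfect localities, and obtained an affirmative answer only modulo certain commutator subgroups.

For a finite group $\Gamma$, let $\Delta(\Gamma)$ be the nerve of its poset of nontrivial $p$-subgroups.

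**Theorem B.** *For a saturated fusion system $\mathcal F$, the following are equivalent.*

- (a) *Every morphism from $\mathcal F$ to a saturated fusion system is realizable.*
- (b) *Every injective morphism from $\mathcal F$ to the fusion system of a finite group is realizable.*
- (c) *$H^i(\Delta(\mathrm{Out}_{\mathcal F}(P)))=0$ for all $i\ge1$ and all $\mathcal F$-centric subgroups $P$.*

For example, by the Borel–Tits and Solomon–Tits theorems, the $p$-fusion system of $SL_n(p^a)$ satisfies (c) exactly when $n\le3$.

The next theorem rules out a functor even if no compatibility with the maps $B\gamma$ is required.

**Theorem C.** *For every prime $p$ there are finite solvable groups $G$ and $H$ such that the $p$-fusion system of $G$ is a retract of that of $H$, but $BG^\wedge_p$ is not a homotopy retract of $BH^\wedge_p$. For $p=2$ one can take $G=\Sigma_4\times\Sigma_4$.*

*Consequently, no functor from saturated fusion systems to the homotopy category of spaces sends each $\mathcal F$ to a space equivalent to $B\mathcal F$.*

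Theorems A and B use a common method. Lannes' theory computes the cohomology of $\mathrm{Map}(BP,-)$ by induction along a subnormal series of $P$, an induction that goes back to Dwyer and Zabrodsky [DZ]. We carry transfer operators and Mayer–Vietoris sequences through this induction.

## 2. Mapping spaces and transfers

Spaces are simplicial sets, and targets of mapping spaces are Kan complexes. A space is *$p$-finite* if it has finitely many components, each with finitely many nontrivial homotopy groups, all of them finite $p$-groups. Each component is then a finite tower of principal $K(k,i)$-fibrations. If $Y$ is $p$-finite and $P$ is a finite $p$-group, then $\mathrm{Map}(BP,Y)$ is $p$-finite.

Let $X$ be connected, with $H^*X$ of finite type. Let $X_n$ be the $n$th Postnikov section of the $n$th stage of its Bousfield–Kan tower. These spaces are $p$-finite, and [BK, Chapters I and III]
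$$X^\wedge_p\simeq\operatorname{holim}X_n,\qquad \operatorname{colim}H^*X_n\cong H^*X. \tag{2.1}$$
All homotopy groups involved are finite, so $[BP,X^\wedge_p]=\lim\,[BP,X_n]$.

### Lannes' functor

Let $C$ be a group of order $p$. The functor $\mathrm{Fix}$, from unstable $H^*BC$-modules to unstable modules over the Steenrod algebra, is left adjoint to $H^*BC\otimes-$. For a $C$-space $Z$, restriction of Borel cohomology to the fixed points has an adjoint
$$\lambda_Z\colon \mathrm{Fix}\,H^*_C(Z)\longrightarrow H^*(Z^C).$$
We use the following results of Lannes [La, §3.4 and Chapter 4]; see also [DS].

**(L1)** The functor $\mathrm{Fix}$ is exact, and commutes with colimits and suspension.

**(L2)** If $Z$ is $p$-finite and $Z^C\to Z^{hC}$ is an equivalence, then $\lambda_Z$ is an isomorphism.

Statement (L2) is the isomorphism $TH^*Y\cong H^*\mathrm{Map}(BC,Y)$ for the $p$-finite space $Y=Z_{hC}$, restricted to the components over the identity of $BC$. It applies to $Z=\mathrm{Map}(K,Y')$ whenever $C$ acts freely on $K$, the space $K$ is a classifying space of a finite $p$-group, and $Y'$ is $p$-finite.

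**Lemma 2.1.** *Let $Z'\to Z$ be a $C$-equivariant covering with finite, possibly empty, fibres. Then $\lambda$ intertwines its transfer with the transfer of the covering $Z'^C\to Z^C$.*

*Proof.* Transfers are $H^*BC$-linear, commute with Steenrod operations, and commute with pullback. The preimage of $Z^C$ in $Z'$ is $Z'^C\sqcup Z''$, where $C$ acts freely on $Z''$. By adjunction, it suffices to show that the transfer of
$$Z''_{hC}\longrightarrow BC\times Z''/C\longrightarrow BC\times Z^C$$
is zero. The first map is a $p$-fold covering. It is surjective in cohomology, because $Z''_{hC}\to Z''/C$ is an equivalence. Pullback followed by transfer is multiplication by $p$, so its transfer is zero. ∎

### Operators

An *operator* $w$ is a formal $k$-linear combination of pairs $(Q,\psi)$, with $Q\le S$ and $\psi\colon Q\to S$ a homomorphism. Represent each pair by a span $BS\leftarrow B_Q\to BS$. Here the left map is the covering associated to $Q$, and the right map represents $B\psi$.

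For connected $K$, applying $\mathrm{Map}(K,-)$ gives a span whose left map is again a finite covering. By pullback and transfer, $w$ therefore acts on $H^*\mathrm{Map}(K,BS)$. It also acts on the Borel cohomology of this space, for any simplicial group acting on $K$. We write $M[w^{-1}]$ for the colimit of $M\xrightarrow{w}M\xrightarrow{w}\cdots$.

**Proposition 2.2.** *Let $X$ be connected and $p$-complete, and let $f\colon BS\to X$ be a map. Let $w$ be an operator such that*
$$H^*X\longrightarrow H^*(BS)[w^{-1}]$$
*is an isomorphism. Let $P$ be a finite $p$-group, and let $\mathcal G$ be a degreewise finite simplicial group acting on a space $K\simeq BP$. Then*
$$\operatorname{colim}_nH^*_{\mathcal G}\mathrm{Map}(K,X_n)\longrightarrow H^*_{\mathcal G}\big(\mathrm{Map}(K,BS)\big)[w^{-1}]$$
*is an isomorphism.*

*Proof.* The hypothesis implies that $H^*X$ has finite type.

For a given $P$, the case $\mathcal G=1$ implies the general case. Indeed, pullbacks and transfers preserve the filtration by the skeleta of $B\mathcal G$. They therefore act on the Serre spectral sequences, and on $E_2$ they act through the cohomology of the fibres. Filtered colimits are exact, and they commute with $H^i(B\mathcal G;-)$ because $B\mathcal G$ is degreewise finite. After passing to the colimits we thus have an isomorphism of $E_2$-terms, and hence of abutments.

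The case $\mathcal G=1$ does not depend on the model $K$. We prove it by induction on $|P|$. For $P=1$ it follows from the hypothesis and (2.1).

Otherwise, choose $P_0\lhd P$ of index $p$, and put $C=P/P_0$ and $K=EP/P_0$. By induction,
$$\operatorname{colim}_nH^*_C\mathrm{Map}(K,X_n)\cong H^*_C\big(\mathrm{Map}(K,BS)\big)[w^{-1}].$$
Apply $\mathrm{Fix}$. Since $\mathrm{Map}(K,Y)^C=\mathrm{Map}(BP,Y)$, the result for $P$ follows from (L1), (L2) and Lemma 2.1. ∎

We spell out the conclusion in degree zero. Put
$$\mathrm{Rep}(P,S)=\mathrm{Hom}(P,S)/S=[BP,BS],\qquad M_P=k\,\mathrm{Rep}(P,S).$$
Let $w_P$ be the endomorphism of $M_P$ dual to $w$. For a single pair $(Q,\psi)$ it is
$$[\chi]\longmapsto\sum_{gQ\in(S/Q)^{\chi(P)}}[\psi\circ c_g^{-1}\circ\chi],\qquad\text{where } c_g(x)=gxg^{-1}. \tag{2.2}$$
Write $M_P=U_P\oplus U'_P$, where $w_P$ is invertible on $U_P$ and nilpotent on $U'_P$. Let $f_P\colon M_P\to k[BP,X]$ be the map induced by $f$.

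**Corollary 2.3.** *Under the hypotheses of Proposition 2.2, the set $[BP,X]$ is finite, and $f_P$ restricts to an isomorphism $U_P\cong k[BP,X]$. In particular, every map $BP\to X$ factors through $f$ up to homotopy.*

*Proof.* The proposition identifies the locally constant functions on the profinite set $[BP,X]$ with the dual of the finite-dimensional space $U_P$. ∎

## 3. Cohomological recognition

We prove (4)⇒(1). Assume (4), and let $w$ be an operator inducing the given idempotent, with all its homomorphisms $\psi$ injective. The hypotheses of Proposition 2.2 hold. Define a fusion system $\mathcal F$ over $S$ by
$$\mathrm{Hom}_{\mathcal F}(P,Q)=\{\varphi\colon P\to Q\mid f|_{BQ}\circ B\varphi\simeq f|_{BP}\}.$$
These homomorphisms are injective because $f$ is faithful. Recall that $P$ is *centric* if $C_S(\varphi P)\le\varphi P$ for all $\varphi\in\mathrm{Hom}_{\mathcal F}(P,S)$.

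Let $\pi_P\colon M_P\to U_P$ be the projection with kernel $\ker f_P$. Thus $\pi_P[\chi]$ depends only on the homotopy class of $fB\chi$, and $f_P\pi_P=f_P$.

By (2.2), $w_P$ preserves both the span $M_P^{\rm inj}$ of the injective classes and the span of the remaining classes. Since $f$ is faithful, these two sets of classes have disjoint images in $[BP,X]$. It follows that $\pi_P$ preserves $M_P^{\rm inj}$.

**Lemma 3.1.** *Let $P$ have index $p$ in a finite $p$-group $R$, and let $\rho\colon R\to S$ be a homomorphism. Then the restriction of $\pi_R[\rho]$ to $P$ is obtained from $\pi_P[\rho|_P]$ by deleting the terms not fixed by $R/P$.*

*Proof.* The group $C=R/P$ acts by precomposition on $M_P$ and on $k[BP,X]$, and this action commutes with $w_P$ and $f_P$. For a $kC$-module $M$, let $\widehat H(M)$ be $M^C$ modulo norms. If $M$ is a permutation module, then $\widehat H(M)$ has the fixed basis elements as a basis, and $M^C\to\widehat H(M)$ deletes the other terms.

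Restriction defines a map $M_R\to\widehat H(M_P)$, and this map commutes with $w$. To see this, apply (2.2) to $\chi|_P$, where $\chi\colon R\to S$. The cosets fixed by $\chi(R)$ give the restriction of $w_R[\chi]$. The other cosets fixed by $\chi(P)$ lie in free $C$-orbits, and each such orbit contributes a norm.

Hence $U_R$ maps into the summand $\widehat H(U_P)$ of $\widehat H(M_P)$. Both $\pi_R[\rho]|_P$ and $\pi_P[\rho|_P]$ therefore define elements of $\widehat H(U_P)$. The isomorphism $\widehat H(U_P)\cong\widehat H(k[BP,X])$ sends both to the class of $fB\rho|_{BP}$, so they are equal. Finally, every term of $\pi_R[\rho]|_P$ is fixed by $C$. ∎

**Lemma 3.2.** *Every morphism of $\mathcal F$ is a composite of restrictions of morphisms between centric subgroups.*

*Proof.* Let $P\le S$ be noncentric. Let $\approx$ be the equivalence relation on injections $P\to S$ generated by
$$\chi\approx\alpha\chi\qquad\text{for }\chi(P)<R\le S\text{ and }\alpha\in\mathrm{Hom}_{\mathcal F}(R,S).$$
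It contains $S$-conjugacy, since $P\ne S$. By downward induction on $|P|$, it suffices to show that $\mathrm{Hom}_{\mathcal F}(P,S)$ is a single equivalence class.

Let $q$ be the quotient map from $M_P^{\rm inj}$ to the vector space on the equivalence classes. The element $u=\pi_P[\chi]$ is the same for all $\chi\in\mathrm{Hom}_{\mathcal F}(P,S)$.

Given such a $\chi$, let $R\le S$ contain $\chi(P)$ with index $p$, and let $\iota_R$ be its inclusion in $S$. Put
$$v(\chi,R)=\pi_R[\iota_R]\circ\chi\in M_P^{\rm inj}.$$
By Lemma 3.1, $v(\chi,R)$ is obtained from $u$ by deleting the terms not fixed by $R/\chi(P)$.

If two injections $\rho,\rho'\colon R\to S$ satisfy $fB\rho\simeq fB\rho'$, then $\rho'\rho^{-1}$ lies in $\mathcal F$, and so $\rho\chi\approx\rho'\chi$. Since $f_R\pi_R=f_R$, this gives
$$q\big(v(\chi,R)\big)=q[\chi]. \tag{3.1}$$

Call an injection $\chi$ *large* if $C_S(\chi P)\not\le\chi P$. Some element of $\mathrm{Hom}_{\mathcal F}(P,S)$ is large. For any such $\chi$ we may take $R=\langle\chi P,z\rangle$, with $z$ centralizing $\chi P$. Then no terms are deleted, so $u=v(\chi,R)$. This has two consequences:

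- $q[\chi]=q(u)$ for every large $\chi\in\mathrm{Hom}_{\mathcal F}(P,S)$;
- every term of $u$ is large, since it extends to an injection of $R$.

Now let $\chi\in\mathrm{Hom}_{\mathcal F}(P,S)$ be arbitrary, and choose any $R$ as above. By (3.1), some term $[\chi']$ of $v(\chi,R)$ satisfies $\chi'\approx\chi$. Then $\chi'$ lies in $\mathcal F$, and it is large because $[\chi']$ is a term of $u$. Hence $q[\chi]=q[\chi']=q(u)$, which is independent of $\chi$. ∎

Multiplication $Z(P)\times P\to P$ gives an action of the simplicial group $BZ(P)$ on $BP$, and so on the mapping spaces out of $BP$.

**Lemma 3.3.** *If $P$ is centric, the orbit map $BZ(P)\to\mathrm{Map}(BP,X)_{f|BP}$ is an equivalence.*

*Proof.* Put $\mathcal G=BZ(P)$. Let $Y_n$ be the component of $\mathrm{Map}(BP,X_n)$ determined by $f|_{BP}$, and let $W_n=(Y_n)_{h\mathcal G}$. This is a connected $p$-finite space.

Since $[BP,X]$ is finite, it injects into $[BP,X_n]$ for large $n$. For such $n$, the preimage of $Y_n$ in $\mathrm{Map}(BP,BS)$ consists of the components of the maps $B\chi$ with $\chi\in\mathrm{Hom}_{\mathcal F}(P,S)$. Such a component is equivalent to $BC_S(\chi P)=B\chi(Z(P))$, so its Borel construction is contractible.

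Take a class of positive degree in $H^*W_n$, and extend it by zero to $H^*_{\mathcal G}\mathrm{Map}(BP,X_n)$. It maps to zero in $H^*_{\mathcal G}\mathrm{Map}(BP,BS)$. By Proposition 2.2, it vanishes in $H^*W_m$ for some $m\ge n$.

Induction up a finite principal Postnikov tower of $W_n$ now shows that $W_m\to W_n$ is null-homotopic for $m\gg n$. So $\operatorname{holim}W_n$ is contractible. The lemma follows by taking the homotopy limit of the fibre sequences $\mathcal G\to Y_n\to W_n$. ∎

We now work in the $\infty$-category of spaces over $X$. For centric $P$ and $Q$, the space $\mathrm{Map}_{/X}(BP,BQ)$ is the homotopy fibre of
$$\mathrm{Map}(BP,BQ)\longrightarrow\mathrm{Map}(BP,X)$$
over $f|_{BP}$. By Lemma 3.3, each component of the source lying over the component of $f|_{BP}$ maps to it by an equivalence. Therefore
$$\mathrm{Map}_{/X}(BP,BQ)\simeq \mathrm{Inn}(Q)\backslash\mathrm{Hom}_{\mathcal F}(P,Q). \tag{3.2}$$

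The next argument follows the idea of [BLO3].

**Lemma 3.4.** *The fusion system $\mathcal F$ is saturated.*

*Proof.* We use the criterion of [BCGLO, Theorem 2.2], in the form of [AKO, Theorem I.3.10]. A fusion system satisfying the conclusion of Lemma 3.2 is saturated if every centric subgroup is $\mathcal F$-conjugate to a subgroup $P$ with the following two properties.

- (i) $\mathrm{Aut}_S(P)$ is a Sylow $p$-subgroup of $\mathrm{Aut}_{\mathcal F}(P)$.
- (ii) Every $\mathcal F$-isomorphism $\varphi\colon Q\to P$ extends in $\mathcal F$ to $N_\varphi=\{g\in N_S(Q)\mid\varphi c_g\varphi^{-1}\in\mathrm{Aut}_S(P)\}$.

Let $P$ be centric. By (3.2), the discrete group $\mathrm{Out}_{\mathcal F}(P)$ acts on $BP$ over $X$. The homotopy orbit space is $BN$, where $N$ is an extension of $\mathrm{Out}_{\mathcal F}(P)$ by $P$ with $\mathrm{Aut}_N(P)=\mathrm{Aut}_{\mathcal F}(P)$. So $f|_{BP}$ extends to $BN$.

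Let $T$ be a Sylow $p$-subgroup of $N$. By Corollary 2.3, the map $BT\to X$ is homotopic to $fB\rho$ for some $\rho\colon T\to S$. Then $\rho|_P$ lies in $\mathcal F$. It carries the Sylow subgroup $\mathrm{Aut}_T(P)$ of $\mathrm{Aut}_{\mathcal F}(P)$ into $\mathrm{Aut}_S(\rho P)$. Thus $\rho P$ satisfies (i).

We claim that every centric $P$ satisfies (ii). The groups $N_\varphi/Q$ and $N_S(P)/P=\mathrm{Out}_S(P)$ act over $X$ on $BQ$ and $BP$, with homotopy orbit spaces $BN_\varphi$ and $BN_S(P)$. Conjugation by $\varphi$ defines a homomorphism $N_\varphi/Q\to N_S(P)/P$. Since the mapping spaces (3.2) are discrete, the equivalence $B\varphi$ is coherently equivariant over $X$ for this homomorphism.

Taking homotopy orbits gives a map $BN_\varphi\to BN_S(P)$ over $X$ that extends $B\varphi$. It is induced by a homomorphism, which lies in $\mathcal F$. After conjugation in $N_S(P)$, this homomorphism extends $\varphi$. ∎

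**Lemma 3.5.** $f^*H^*X=H^*(\mathcal F)$.

*Proof.* Clearly $f^*H^*X\subseteq H^*(\mathcal F)$. Since $H^*BS=f^*H^*X\oplus\ker w$, it suffices to show that a stable element $x$ with $wx=0$ is zero.

Suppose not, and choose $P\le S$ of least order with $x|_P\ne0$. Then $x$ pulls back to zero along every homomorphism whose image has order less than $|P|$. Define $\hat x\colon M_P\to H^*BP$ by $[\chi]\mapsto\chi^*x$.

In the double coset formula for $\chi^*(wx)$, the transfers from proper subgroups of $P$ vanish. The remaining terms are those of (2.2). Hence $\hat x\circ w_P=0$, so $\hat x$ vanishes on $U_P$.

On the other hand, $\hat x$ kills the noninjective classes and $x$ is stable, so $\hat x$ factors through $f_P$. Since $f_P$ maps $U_P$ onto $k[BP,X]$, we get $\hat x=0$. This contradicts $x|_P\neq0$. ∎

*Proof of (4)⇒(1).* By (3.2), the objects $BP$ with $P$ centric span a full subcategory of spaces over $X$ that is equivalent to the centric orbit category $\mathcal O=\mathcal O(\mathcal F^c)$. Forgetting the maps to $X$, and rectifying, gives a functor $\widetilde B$ from $\mathcal O$ to spaces that lifts the homotopy functor $P\mapsto BP$. It comes with a map $\operatorname{hocolim}\widetilde B\to X$ extending $f$.

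For a saturated fusion system, every such lifting arises from a centric linking system $\mathcal L$, and $\operatorname{hocolim}\widetilde B\simeq|\mathcal L|$ under $BS$ ([BLO2, Propositions 2.2 and 2.3], [AKO, §III.5]). Both $H^*|\mathcal L|$ and $H^*X$ restrict isomorphically onto $H^*(\mathcal F)$, the latter by Lemma 3.5. So $|\mathcal L|\to X$ is a mod $p$ equivalence, and $|\mathcal L|^\wedge_p\simeq X$ under $BS$. ∎

## 4. Retractive transfers

We prove (2)⇒(4), which completes the proof of Theorem A. The idea of reading Frobenius reciprocity on fixed points is due to Ragnarsson and Stancu [RS].

We use the Segal conjecture [Ca, LMM] in the following form. For finite $p$-groups $S$ and $S'$, the homotopy classes of maps $(\Sigma^\infty_+BS)^\wedge_p\to(\Sigma^\infty_+BS')^\wedge_p$ form a free $\mathbb Z_p$-module. A basis consists of the maps $B\psi\circ\mathrm{tr}_Q$, one for each conjugacy class of pairs $(Q\le S,\ \psi\colon Q\to S')$. Composition corresponds to pullback of spans, and smash product to product of spans.

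For such a map $a$, formula (2.2) defines a homomorphism
$$a_P\colon\mathbb Z_p\mathrm{Rep}(P,S)\longrightarrow\mathbb Z_p\mathrm{Rep}(P,S').$$
Since $\mathrm{Map}(BP,-)$ preserves pullbacks and products, the assignment $a\mapsto a_P$ respects composition and sends smash products to tensor products.

Let $t$ be a retractive transfer. Put $e=tf$, and let $w$ be the operator obtained by reducing the coefficients of $e$ mod $p$. Then $f^*$ is injective, and $w$ acts on $H^*BS$ as the idempotent $f^*t^*$, whose image is $f^*H^*X$. It remains to show that every pair occurring in $e$ is injective.

Corollary 2.3 applies, and $w_P$ is idempotent. If $fB\chi\simeq fB\chi'$, then $eB\chi\simeq eB\chi'$, and evaluation on $[\mathrm{id}_P]$ gives $w_P[\chi]=w_P[\chi']$. Thus $\ker f_P\subseteq\ker w_P$. Both kernels are complements of $U_P$, so
$$\ker f_P=\ker w_P. \tag{4.1}$$

Compose the second identity of (1.1) with $t\wedge1$ on the left and with $f$ on the right. This gives
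$$(e\wedge e)\Delta\simeq(e\wedge1)\Delta e.$$
For $Q\le S$, write $e_Q[\iota_Q]=\sum m_\chi[\chi]$. Evaluating the last identity on $[\iota_Q]$ gives
$$\sum m_\chi\, e_Q[\iota_Q]\otimes[\chi]=\sum m_\chi\, e_Q[\chi]\otimes[\chi].$$
So if $m_\chi\ne0$, then $e_Q[\chi]=e_Q[\iota_Q]$. By (4.1) this implies $fB\chi\simeq f|_{BQ}$, and hence $\chi$ is injective.

Suppose that a pair $(Q,\psi)$ with $\psi$ noninjective occurs in $e$, and choose one with $|Q|$ maximal. A pair $(Q',\psi')$ occurring in $e$ contributes to $m_\psi$ only if there is $g\in S$ with $g^{-1}Qg\le Q'$ and $[\psi'c_g^{-1}]=[\psi]$. Then $\psi'$ is noninjective, so by maximality the two pairs are conjugate.

Hence $m_\psi$ is a positive integer multiple of the coefficient of $(Q,\psi)$ in $e$. In particular $m_\psi\ne0$, so $\psi$ is injective. This contradiction proves (4). ∎

## 5. Proof of Theorem B

The implication (a)⇒(b) is trivial.

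### (c)⇒(a)

This direction is standard obstruction theory. Put $\mathcal O=\mathcal O(\mathcal F^c)$. We first show that $\lim^i_{\mathcal O}A=0$ for all $i\ge2$ and all contravariant functors $A$ from $\mathcal O$ to $\mathbb Z_p$-modules.

By filtering $A$, we may assume that it is concentrated on the class of a single subgroup $P$. Put $\Gamma=\mathrm{Out}_{\mathcal F}(P)$. By [BLO2, Proposition 3.2] and [Gr],
$$\lim\nolimits^i_{\mathcal O}A\cong H^{i-1}\mathrm{Hom}_\Gamma\big(\widetilde C_*(\Delta(\Gamma);\mathbb Z_p),A(P)\big).$$
The augmented chain complex $\widetilde C_*$ is chain homotopy equivalent to a bounded complex of finitely generated projective $\mathbb Z_p\Gamma$-modules [We].

If the top degree of this complex is at least $1$, then by (c) its top differential is injective mod $p$. That differential therefore splits over $\mathbb Z_p$. It then splits over $\mathbb Z_p\Gamma$, since projective modules are relatively injective. Cancelling repeatedly leaves a complex in degrees $\le0$, which proves the vanishing.

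Now let $\gamma\colon\mathcal F\to\mathcal F'$ be a morphism, and write $|\mathcal L|\simeq\operatorname{hocolim}_{\mathcal O}\widetilde B$. Let $D(P)$ be the component of $\mathrm{Map}(\widetilde B(P),B\mathcal F')$ containing $\theta'B\gamma|_{BP}$. These components form a diagram, because $\gamma$ is fusion-preserving. A point of $\operatorname{holim}D$ gives a map $|\mathcal L|\to B\mathcal F'$ whose $p$-completion realizes $\gamma$.

Each $D(P)$ is the classifying space of a centralizer fusion system [BLO2, Theorem 6.3]. Its homotopy groups are therefore finite $p$-groups ([BLO2, Proposition 1.12], [R2]). Take the functorial Postnikov tower of $D$, and refine its first stage by the derived series of the fundamental groups.

Each stage has fibres $K(A,n)$, with $n\ge1$ and $A$ an abelian $p$-group. The obstruction to lifting a point of the homotopy limit through such a stage lies in $\lim^{n+1}_{\mathcal O}$ of a functor to $\mathbb Z_p$-modules (compare [Wo]). All these groups vanish, so $\operatorname{holim}D$ is nonempty. ∎

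### (b)⇒(c)

**The target groups.** Let $\varphi\colon P_\varphi\to S$ range over all morphisms of $\mathcal F$ with target $S$. Following Leary and Stancu [LS], put
$$\Pi=\langle S,\ t_\varphi\mid t_\varphi xt_\varphi^{-1}=\varphi(x)\text{ for }x\in P_\varphi\rangle .$$
This is the fundamental group of a finite graph of finite groups. So it contains $S$, and it has a finitely generated free normal subgroup $J$ of finite index. Put
$$J_0=J,\qquad J_{n+1}=[J_n,J_n]J_n^p,\qquad H_n=\Pi/J_n.$$
Each $H_n$ is finite and contains $S$. The inclusion of $S$ in a Sylow subgroup of $H_n$ is an injective morphism $\gamma_n$ from $\mathcal F$ to the fusion system of $H_n$. We prove (c) assuming that every $\gamma_n$ is realizable.

For a space $K$, let $\mathcal B(K)$ be the homotopy coequalizer of
$$\coprod_\varphi\mathrm{Map}(K,BP_\varphi)\rightrightarrows\mathrm{Map}(K,BS),$$
where the two maps are induced by the inclusions and by the maps $\varphi$. Thus $\mathcal B(*)\simeq B\Pi$.

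A finitely generated free group has the same cohomology as the continuous cohomology of its pro-$p$ completion. So $\operatorname{colim}H^*(J/J_n)\cong H^*(J)$, and the Hochschild–Serre spectral sequence gives $\operatorname{colim}H^*BH_n\cong H^*B\Pi$.

In this section, let $X_n$ denote the $n$th space of the tower (2.1) for $BH_n$. We obtain a tower of $p$-finite spaces under $\mathcal B(*)$, with maps $(BH_n)^\wedge_p\to X_n$, such that $\operatorname{colim}H^*X_n\cong H^*\mathcal B(*)$.

**Lemma 5.1.** *For every finite $p$-group $R$, the natural maps $\mathcal B(BR)\to\mathrm{Map}(BR,X_n)$ induce an isomorphism*
$$\operatorname{colim}_nH^*\mathrm{Map}(BR,X_n)\cong H^*\mathcal B(BR).$$

*Proof.* We use induction on $|R|$, having just treated $R=1$. Choose $R_0\lhd R$ of index $p$, and put $C=R/R_0$ and $K=ER/R_0$. By induction and the Serre spectral sequence,
$$\operatorname{colim}H^*_C\mathrm{Map}(K,X_n)\cong H^*_C\mathcal B(K).$$
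By (L2), $\lambda$ is an isomorphism for $\mathrm{Map}(K,X_n)$, $\mathrm{Map}(K,BS)$ and $\mathrm{Map}(K,BP_\varphi)$. By (L1) and the Mayer–Vietoris sequence, it is also an isomorphism for $\mathcal B(K)$. Since $\mathcal B(K)^C=\mathcal B(BR)$, applying $\mathrm{Fix}$ proves the lemma. ∎

**A relative cohomology group.** Fix a centric subgroup $P$. Put $N=\mathrm{Aut}_{\mathcal L}(P)$ and $\Gamma=N/P=\mathrm{Out}_{\mathcal F}(P)$. There is a map $BN\to B\mathcal F$ extending $\theta|_{BP}$.

Let $\mathcal P$ be the poset of $p$-subgroups of $N$ containing $P$, and let $\mathcal P'=\mathcal P\smallsetminus\{P\}$. For a contravariant functor $D$ from $\mathcal P$ to spaces, put
$$h^*(D)=H^*\big(\operatorname{hocolim}_{\mathcal P^{\rm op}}D,\ \operatorname{hocolim}_{\mathcal P'^{\rm op}}D\big).$$
The first homotopy colimit is equivalent to $D(P)$, so $h^*(D)$ is a module over $H^0D(P)$. For the one-point functor we have
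$$h^{i+1}(*)\cong H^i\Delta(\Gamma)\qquad(i\ge1).$$
Let $u\in h^{i+1}(*)$ with $i\ge1$. We must show that $u=0$. We also write $u$ for its pullback to any $h^{i+1}(D)$.

For $R\in\mathcal P$, put
$$D(R)=\mathcal B(EN/R),\qquad D_n(R)=\mathrm{Map}(EN/R,X_n).$$
Since $\mathcal P$ is finite, Lemma 5.1 gives
$$\operatorname{colim}_n h^*(D_n)\cong h^*(D). \tag{5.1}$$

**Reduction to a graph.** Let $Y$ be the graph with vertex set $\mathrm{Rep}(P,S)$ and edge set $\coprod_\varphi\mathrm{Rep}(P,P_\varphi)$. The group $\Gamma$ acts on $Y$ by precomposition. Collapsing the components of the mapping spaces gives a map $D(P)\to Y$, which carries $D(R)$ into $Y^{R/P}$.

The injective classes form a union of components $Y_0$ of $Y$. Let $\varepsilon\in H^0D(P)$ be the characteristic function of the preimage of $Y_0$.

The stabilizer in $\Gamma$ of a cell of $Y_0$ is a $p$-group. Indeed, if the cell is represented by the injection $\chi$, its stabilizer is contained in $\chi^{-1}\mathrm{Out}_S(\chi P)\chi$.

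The functor $\mathcal Y(R)=Y_0^{R/P}$ is therefore built from cells $\mathcal Y_T\times\Delta^j$, with $j\le1$ and $T\in\mathcal P$. Here $\mathcal Y_T(R)$ is a point if $R\le T$ and is empty otherwise. Now
$$h^*(\mathcal Y_T)=H^*(|\mathcal P_{\le T}|,|\mathcal P'_{\le T}|)$$
is concentrated in degree zero, because the first space is contractible and the second is contractible or empty. Hence $h^j(\mathcal Y)=0$ for $j\ge2$.

On the part of $D$ lying over $Y_0$, the class $u$ is pulled back from $h^{i+1}(\mathcal Y)=0$. Thus $\varepsilon u=0$ in $h^{i+1}(D)$.

**Conclusion.** By Lemma 5.1 and (5.1), for large $n$ the class $\varepsilon$ is the pullback of some $\varepsilon_n\in H^0D_n(P)$ with $\varepsilon_nu=0$ in $h^{i+1}(D_n)$. A realization of $\gamma_n$ gives a map
$$BN\longrightarrow B\mathcal F\longrightarrow(BH_n)^\wedge_p\longrightarrow X_n.$$
Its restrictions to the spaces $EN/R$ form a natural transformation $s\colon *\to D_n$. The point $s(P)$ lies in the component determined by the inclusion $P\le S$, so $s^*\varepsilon_n=1$. Therefore
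$$u=s^*(\varepsilon_nu)=0.$$
This proves (c), and completes the proof of Theorem B. ∎

## 6. Proof of Theorem C

This section is independent of the preceding ones.

Choose a prime $q\equiv1\pmod p$. For $i=1,2$, let $A_i\rtimes C_i$ be the nonabelian group with $|A_i|=q$ and $|C_i|=p$. Put
$$U=C_1\times C_2,\qquad\Gamma=(A_1\times A_2)\rtimes U,\qquad\widetilde\Gamma=(A_1*A_2)\rtimes U,$$
where $C_i$ acts trivially on $A_{3-i}$. Note that $O_p(\Gamma)=1$.

The groups $\Gamma_1=A_2\rtimes U$ and $\Gamma_2=A_1\rtimes U$ are subgroups of both $\Gamma$ and $\widetilde\Gamma$. They generate $\widetilde\Gamma$, and $\Gamma_i$ centralizes $C_i$.

The kernel $J$ of $\widetilde\Gamma\to\Gamma$ is free on the commutators $[a_1,a_2]$ with $1\ne a_i\in A_i$. Define $J_n$ as in Section 5, and put $E_n=\widetilde\Gamma/J_n$.

**Lemma 6.1.** *For some $n$, the surjection $E_n\to\Gamma$ does not split.*

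*Proof.* Suppose that all of them split. The sets of splittings are finite, so there is a splitting $s$ of $\lim E_n\to\Gamma$. The kernel of this map is the pro-$p$ completion $\widehat J$. Moreover $\widetilde\Gamma$ embeds in $\lim E_n$, because free groups are residually $p$.

The group $U$ permutes the given basis of $J$ freely. So the preimage $\widehat J\rtimes U$ of $U$ is the free pro-$p$ product of $U$ and a free pro-$p$ group. In a free pro-$p$ product, every finite subgroup is conjugate into a factor, and the centralizer of a nontrivial element of a factor lies in that factor ([HR], [Ri, Chapter 7]).

After conjugating $s$ by an element of $\widehat J$, we may therefore assume that $s|_U=\mathrm{id}$. For $x\in\Gamma_i$, the element $s(x)x^{-1}$ of $\widehat J$ then centralizes $C_i$, so it is trivial. Thus the finite group $s(\Gamma)$ contains $\Gamma_1$ and $\Gamma_2$. These generate the infinite group $\widetilde\Gamma$, a contradiction. ∎

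Fix such an $n$, and put $E=E_n$. Let $V$ be a faithful finite-dimensional $k\Gamma$-module, and set
$$G=V\rtimes\Gamma,\qquad H=V\rtimes E.$$
Both groups are solvable. For $p=2$, $q=3$ and $V=k^2\oplus k^2$, we get $G=\Sigma_4\times\Sigma_4$. The kernel of $H\to\Gamma$ is a $p$-group, and by Lemma 6.1 this surjection does not split.

**The fusion system of $G$ is a retract of that of $H$.** The Sylow subgroup $S=V\rtimes U$ of $G$ is also a subgroup of the Sylow subgroup $T=V\rtimes((J/J_n)\rtimes U)$ of $H$. The projection $H\to G$ induces a fusion-preserving retraction $T\to S$. We check that the inclusion $\gamma\colon S\to T$ is fusion-preserving.

Let $P\le S$ and $g\in G$ satisfy $gPg^{-1}\le S$. If $P\le V$, then every lift of $g$ to $H$ acts on $P$ as $g$ does.

Otherwise $P$ projects onto some $C_i$. Since $C_i$ is its own normalizer in $A_i\rtimes C_i$, it follows that $g\in V\rtimes\Gamma_i$. This group embeds in $H$ by a homomorphism extending $\gamma$. So in both cases the conjugation by $g$ is realized in $H$.

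**The space $BG^\wedge_p$ is not a retract of $BH^\wedge_p$.** We use [BLO1, Proposition 2.1]. For a finite group $H$ and a finite $p$-group $V$, it states that
$$[BV,BH^\wedge_p]=\mathrm{Rep}(V,H),\qquad \mathrm{Map}(BV,BH^\wedge_p)_{B\rho}\simeq BC_H(\rho V)^\wedge_p.$$

Suppose that $h\colon BG^\wedge_p\to BH^\wedge_p$ has a left homotopy inverse. Then $h|_{BV}$ is induced by an injection $\rho\colon V\to H$. For every $x\in\Gamma$, the homomorphism $\rho c_x$ is $H$-conjugate to $\rho$. So $|\Gamma|$ divides $|N_H(\rho V):C_H(\rho V)|$. Since $|H|/|\Gamma|$ is a power of $p$, the centralizer $C_H(\rho V)$ is a $p$-group.

Use the model $BV=EG/V$. The $\Gamma$-equivariant map
$$\mathrm{Map}(BV,BH)_{B\rho}\longrightarrow\mathrm{Map}(BV,BH^\wedge_p)_{B\rho}$$
is then an equivalence. Since $\mathrm{Map}(BG,-)\simeq\mathrm{Map}(BV,-)^{h\Gamma}$, the composite $BG\to BH^\wedge_p$ lifts to $BH$. We obtain a homomorphism $\sigma\colon G\to H$ that is injective on $V$.

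The kernel of $\sigma$ is a normal subgroup meeting $V$ trivially. It thus lies in $C_G(V)=V$, and so it is trivial. Since $O_p(\Gamma)=1$, the subgroup $\sigma(\Gamma)$ meets the kernel of $H\to\Gamma$ trivially. It is therefore a complement to that kernel, contradicting the choice of $E$.

Functors preserve retracts, so the last assertion of Theorem C follows. ∎

**Remark.** This example also answers Puig's question [Pu, §1.11] in the negative. The automorphism groups of $V$ in the perfect localities of $G$ and $H$ are $G$ and $H$ themselves. A functor lifting $\gamma$ would give a homomorphism $G\to H$ over $\Gamma$, and hence a splitting of $H\to\Gamma$.
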